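\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=\normalfont(\roman*),itemsep=1pt}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Spec}{Spec}
\def\rr{\mathbb R}\def\cc{\mathbb C}\def\ff{\mathbb F}\def\dd{\mathbb D}
\def\ee{\mathbb E}\def\pp{\mathbb P}
\def\e{\mathrm e}\def\ii{\mathrm i}\def\eps{\varepsilon}
\def\del{\partial}\def\dbar{\bar\partial}\def\tp{\mathfrak t}\def\HS{\mathrm{HS}}
\def\bx{\mathbf x}\def\br{\mathbf r}\def\bu{\mathbf u}\def\bv{\mathbf v}
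\def\be{\mathbf e}\def\bg{\mathbf g}
\def\cM{\mathcal M}\def\cX{\mathcal X}\def\cU{\mathcal U}\def\cC{\mathcal C}
\def\cW{\mathcal W}\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cD{\mathcal D}
\def\sm{\mathsf m}\def\sn{\mathsf n}
\newcommand{\tn}[1]{\lVert #1\rVert_{*}}

\title{\bf Sharp Constants and Gumbel Laws for\\ Non--Hermitian Eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the largest eigenvector entry of an $N\times N$ matrix with centered i.i.d.\ entries having finite moments of all orders. The maximum of $\|\br\|_\infty$ over all unit eigenvectors is asymptotic to $\sqrt{2\log N/N}$ in the complex case and to $\sqrt{3\log N/N}$ in the real case, and in both cases it has Gumbel fluctuations. For every polynomial rate of decay of the probability we also find the best constant in the isotropic delocalization bound, together with the exact asymptotics of the tail. This sharpens the estimate $O(\sqrt{\log N/N})$ of Cipolloni and Landon \cite{CL}.

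The proof is a direct comparison with the Ginibre ensemble, below the microscopic scale, which requires only two matching moments.
\end{abstract}

\section{Introduction}

Up to a phase, a unit eigenvector $\br$ of a complex Ginibre matrix is a uniform point of the sphere, so that $N|\br(a)|^2$ is close to a standard exponential variable. There are $N^2$ such numbers in the whole eigenbasis. Treating them as independent suggests that
\begin{equation}\label{eq:int1}
N\max_{\br}\|\br\|_\infty^2=2\log N+\mathcal G+o(1)
\end{equation}
in distribution, where $\mathcal G$ is a standard Gumbel variable. To prove this for non-Gaussian matrices one has to compute probabilities of order $N^{-2}$ to leading order, for eigenvectors in every part of the spectrum.

For Wigner matrices much is known about questions of this kind. Delocalization goes back to \cite{ESY}, and the upper bound with the optimal constant is due to Benigni and Lopatto \cite{BL}. Bao, Bucht and Schnelli \cite{BBS} proved the Gumbel law for edge eigenvectors. Osman \cite{OsW} found the precise relation between the size of the largest entry and the decay of the probability. He also proved the Gumbel law for the whole eigenbasis of complex Wigner matrices, and of real ones which match the GOE to four moments.

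For non-Hermitian matrices only the order of magnitude has been known. Rudelson and Vershynin \cite{RV} obtained $\|\br\|_\infty\le C(\log N)^{9/2}/\sqrt N$ for sub-Gaussian entries. The strongest result we are aware of is that of Cipolloni and Landon \cite{CL}: for each $D>0$ there is a $C(D)$ such that, for any deterministic unit vector $\bx$, all unit left and right eigenvectors satisfy
\begin{equation}\label{eq:int2}
|\langle \bx,\br\rangle|\le C(D)\sqrt{\frac{\log N}{N}}
\end{equation}
with probability at least $1-N^{-D}$. They leave open both the dependence of $C(D)$ on $D$ and the smallest constant for which the bound holds with probability tending to one.

We work under the assumptions of \cite{CL}, with $\beta=1$ for real and $\beta=2$ for complex matrices, and strengthen \eqref{eq:int2} as follows.
\begin{enumerate}
\item The bound \eqref{eq:int2} holds with every constant larger than $\sqrt{1+2D/\beta}$, and with no smaller one.
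\item The probability of a large component is computed up to a factor $1+o(1)$, for a single direction or for any deterministic orthonormal family.
\item In the complex case \eqref{eq:int1} holds in every deterministic orthonormal basis. In the real case, and in every real orthonormal basis, it is replaced by
\[
N\max_{\br}\|\br\|_\infty^2=3\log N-\log\log N+\log\frac{4}{3\pi^2}+2\mathcal G+o(1).
\]
\end{enumerate}
The constant $3$ comes from the real eigenvalues. There are only about $\sqrt N$ of them, but the squared entries of their eigenvectors have the heavier tail $\e^{-s/2}$, and so they carry the maximum. Benigni, Coste and Dubach \cite{BCD} showed for real Gaussian matrices that eigenvectors near the real axis are less delocalized in the sense of participation ratios.

Finitely many entries of bulk eigenvectors are known to be asymptotically Gaussian \cite{DYYY,OsS}. These results concern events of probability of order one and are not used here.

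\subsection{Methodology}

As in \cite{CL}, we study eigenvectors through the resolvent $G^z(\ii\eta)$ of the Hermitization of $X-z$. We take $\eta=N^{-1-\eps}$, in the bulk as well as at the edge, and enclose the largest eigenvector component between two observables built from resolvent entries. The upper one is a supremum over $z$. The lower one certifies, by the maximum principle, the presence of a true eigenvector with a large component.

The main step is to compare such observables with their Ginibre counterparts. Its framework is borrowed: we use the interpolation of \cite{KY}, smoothed maxima as in \cite{LLM,BL}, and the iteration for small probabilities of \cite{EX}, which also appears in \cite{CL,OsW}. The new point is that the third and fourth moments need not match, so that no Gaussian divisible ensemble is required. The corresponding terms have naive sizes $N^{1/2}$ and $1$. However, a rotation of two coordinates affects only $O(N)$ matrix entries and preserves their covariance, so it changes expectations by only $O(N^{-1/2})$. Two such rotations remove the third order term. They also turn the fourth order term into sums in which each index occurs twice, and these can be integrated by parts. For Wigner matrices, a different way to avoid Gaussian divisible ensembles was found by Bourgade and Huang \cite{BH} using loop equations.

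It remains to treat the Ginibre ensemble. There the difficulty is the supremum over $z$, since a union bound on the scale $\eta$ loses a factor $N$ and with it the constant. We use instead that the graph of $(X-z)/\eta$ depends holomorphically on $z$. The metric entropy of this curve is controlled by its area, and the area essentially counts eigenvalues.

\subsection{Notations and conventions}

We write $[N]=\{1,\dots,N\}$, and $\Av_a$ for the average over $a\in[N]$. The closed disc with center $w$ and radius $r$ is $B(w,r)$. Scalar products are antilinear in the first argument, and $A_{\bu\bv}=\langle\bu,A\bv\rangle$. As subscripts of a $2N\times2N$ matrix, $a$ and $\hat a$ stand for the coordinate vectors $\be_a$ and $\be_{N+a}$. The transpose, the entrywise conjugate, the operator norm and the Hilbert--Schmidt norm of $A$ are $A^\tp$, $\bar A$, $\|A\|$ and $\|A\|_\HS$.

The relation $f\lesssim g$ means $f\le Cg$ with $C$ independent of $N$, and $N$ is always large. An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-L})$ for every $L$. We write $f\prec g$ or $f=O_\prec(g)$ if, for every $\xi>0$, $|f|\le N^\xi g$ with overwhelming probability, uniformly in all parameters.

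In the complex case $\del_{ab},\dbar_{ab}$ are the Wirtinger derivatives in $X_{ab}$. In the real case both denote the ordinary derivative.

\section{Main results}

\begin{definition}\label{def:model}
We call $X$ an \emph{i.i.d.\ matrix} if its $N^2$ entries are independent copies of $N^{-1/2}\chi$, where $\ee\chi=0$, $\ee|\chi|^2=1$, and $\ee|\chi|^p\le C_p$ for all $p$. Either $\chi$ is real, and we set $\beta=1$, $\ff=\rr$; or $\chi$ is complex with $\ee\chi^2=0$, and we set $\beta=2$, $\ff=\cc$. If $\chi$ is Gaussian, $X$ is a \emph{Ginibre matrix}.
\end{definition}

For a finite deterministic set $\cX\subset\cc^N$ of unit vectors, define
\[
\cM_\cX:=\max_{\bx\in\cX}\ \sup\big\{N|\langle\bx,\br\rangle|^2:\ \|\br\|=1,\ X\br=\sigma\br\text{ for some }\sigma\in\cc\big\}.
\]
We write $\cM_\bx$ if $\cX=\{\bx\}$. The spectrum is not assumed to be simple. Our first result identifies the constant in \eqref{eq:int2}.

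\begin{thm}\label{thm:const}
Let $X$ be an i.i.d.\ matrix, and fix $D\ge0$ and $C>0$.
\begin{enumerate}
\item If $C^2>1+2D/\beta$, then $\pp(\cM_\bx\ge C^2\log N)=o(N^{-D})$, uniformly in unit vectors $\bx\in\cc^N$.
\item If $C^2<1+2D/\beta$, then $N^D\,\pp(\cM_\bx\ge C^2\log N)$ tends to infinity when $D>0$ and to $1$ when $D=0$, uniformly in unit vectors $\bx\in\ff^N$.
\end{enumerate}
\end{thm}

The second result gives the tail itself. Set
\[
p_2(s):=N\e^{-s},\qquad p_1(s):=\frac2\pi\sqrt{\frac Ns}\,\e^{-s/2}.
\]

\begin{thm}\label{thm:tail}
Let $X$ be an i.i.d.\ matrix and fix $K,\kappa>0$. Uniformly in nonempty orthonormal sets $\cX\subset\ff^N$ and in $1\le s\le K\log N$,
\begin{equation}\label{eq:tail}
\pp(\cM_\cX>s)=(1+o(1))\big(1-\e^{-|\cX|p_\beta(s)}\big).
\end{equation}
If $\beta=1$, the upper bound in \eqref{eq:tail} is asserted only for $s\ge(1+\kappa)\log N$.
\end{thm}

Taking $|\cX|=N$ we obtain the following.

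\begin{cor}\label{cor:gumbel}
Let $\cX$ be an orthonormal basis of $\ff^N$, for instance the coordinate basis. For each $t\in\rr$,
\begin{align*}
\pp\big(\cM_\cX\le2\log N+t\big)&\to\exp(-\e^{-t})&&\text{if }\beta=2,\\
\pp\Big(\cM_\cX\le3\log N-\log\log N+\log\frac4{3\pi^2}+2t\Big)&\to\exp(-\e^{-t})&&\text{if }\beta=1.
\end{align*}
\end{cor}

\begin{rem}[Left eigenvectors]
Since $X^\tp$ and $X^*$ are i.i.d.\ matrices, all three statements hold for left eigenvectors too. Theorem 2.2 of \cite{CL} bounds the sum of a left and a right component. It follows from Theorem~\ref{thm:const} with any constant above $2\sqrt{1+2D/\beta}$. Our claims of optimality refer to each of the two terms separately.
\end{rem}

\section{Proof of Theorems \ref{thm:const} and \ref{thm:tail} by comparison}

\subsection{Hermitization and local law}

For $z\in\cc$ and $\eta>0$ let
\[
Y=X-z,\quad R=(Y^*Y+\eta^2)^{-1},\quad \tilde R=(YY^*+\eta^2)^{-1},\quad Q^z=\eta^2R,\quad\tilde Q^z=\eta^2\tilde R.
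\]
Note that $0\le Q^z\le1$. The Hermitization and its resolvent are
\[
H^z=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad
G=G^z(\ii\eta)=(H^z-\ii\eta)^{-1}=\begin{pmatrix}\ii\eta\tilde R&YR\\RY^*&\ii\eta R\end{pmatrix}.
\]
The solution of the Matrix Dyson Equation can be written as
\begin{equation}\label{eq:mde}
M=\begin{pmatrix}\ii\rho&-zu\\-\bar zu&\ii\rho\end{pmatrix},\qquad
|z|^2=\frac1u-\frac{\eta^2}{(1-u)^2},\qquad \rho=\frac{\eta u}{1-u},\qquad u\in(0,1).
\end{equation}
The function $\eta\mapsto\eta\rho$ is increasing. For $\eta<1$ we have $\rho\asymp\eta^{1/3}+(1-|z|)^{1/2}$ if $|z|\le1$, and $\rho\asymp\eta/(|z|-1+\eta^{2/3})$ if $1\le|z|\le2$; see \cite[Section 3]{CL}. We put $\dd:=B(0,1+N^{-2/5})$.

We use three known results. The first is a weaker form of \cite[Theorem 3.1]{CL}; we only need polynomial errors, for which earlier references are given there. The other two are from \cite[Theorem 2.1 and the remark after it, Theorem 2.3]{AEK}.

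\begin{thm}\label{thm:known}
Let $X$ be an i.i.d.\ matrix and fix $\xi>0$.
\begin{enumerate}
\item For deterministic unit vectors $\bu,\bv$ and deterministic $A$ with $\|A\|\le1$,
\[
N^{-1}|\Tr(G-M)A|\prec\frac1{N\eta},\qquad |(G-M)_{\bu\bv}|\prec\sqrt{\frac\rho{N\eta}},
\]
simultaneously for all $|z|\le1+2N^{-2/5}$ and $\eta\le N^{-1/2}$ with $N\eta\rho\ge N^\xi$.
\item With overwhelming probability $\Spec(X)\subset B(0,1+N^{-1/2+\xi})$.
\item If $X$ is Ginibre and $|w|\le2$, then $B(w,N^{-1/2})$ contains $O_\prec(1)$ eigenvalues.
\end{enumerate}
\end{thm}

The function $\eta\mapsto\eta\Im G_{\bu\bu}$ is increasing, so it is $O_\prec(N^{\xi-1})$ when $N\eta\rho\le N^\xi$. By the Ward identity, $|\del_\eta G_{\bu\bv}|\le\eta^{-1}(\Im G_{\bu\bu}\Im G_{\bv\bv})^{1/2}$. Integrating in $\eta$, and using that $\xi$ is arbitrary, we get
\begin{equation}\label{eq:apriori}
|G^z(\ii\eta)_{\bu\bv}|\prec1+\frac1{N\eta}\qquad\text{simultaneously for all }z\in\dd,\ 0<\eta\le N^{-1/2}.
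\end{equation}

\subsection{Resolvent observables below the microscopic scale}

Fix a sufficiently small $\eps>0$. Unless stated otherwise, from now on
\[
\eta=N^{-1-\eps},\qquad\theta=N^{-\eps/4},\qquad\alpha=\eps/20,\qquad\ell=N^{-1/2-\alpha}.
\]
Let $\cW$ be the set of $w\in\ell(\mathbb Z+\ii\mathbb Z)$ with $|w|\le1+N^{-9/20}$, and let $B_w=B(w,\ell)$. Then $B(w,3\ell)\subset\dd$, and the discs $B_w$ cover the spectrum with overwhelming probability. With $\hat\bx=(0,\bx)\in\cc^{2N}$, define
\[
Z_\bx(z):=N\langle\bx,Q^z\bx\rangle=-\ii N\eta\,G^z_{\hat\bx\hat\bx},\qquad\text{so that}\quad\Tr Q^z=\Av_aZ_{\be_a}(z).
\]
For $|\cX|\le N$ and $0\le s\lesssim\log N$, our two observables are
\[
\cU:=\max_{\bx\in\cX}\max_{w\in\cW}\max_{z\in B_w}Z_\bx(z),\qquad
\cC_s:=\max_{\bx\in\cX}\max_{w\in\cW}\min\{c_1,c_2,c_3,c_4\},
\]
where
\begin{align*}
c_1&=\max_{z\in B(w,2\ell)}\Tr Q^z-\tfrac12,&
c_2&=\tfrac14-\max_{|z-w|=2\ell}\Tr Q^z,\\
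c_3&=1+\theta-\max_{z\in B(w,2\ell)}\Tr Q^z,&
c_4&=\theta+\min_{z\in B(w,2\ell)}\big(Z_\bx(z)-s\Tr Q^z\big).
\end{align*}
We will also use $T(z):=\eta(X-z)^{-1}$. It is holomorphic off the spectrum and satisfies
\begin{equation}\label{eq:TQ}
TT^*=Q(1-Q)^{-1}\ge Q.
\end{equation}

\begin{lem}\label{lem:sandwich}
With overwhelming probability $\cM_\cX\le\cU$, and $\cC_s>0$ implies $\cM_\cX>s-N^{-\eps/5}$.
\end{lem}

\begin{proof}
If $X\br=\sigma\br$ and $\|\br\|=1$, then $Q^\sigma\br=\br$ and hence $Q^\sigma\ge\br\br^*$. This gives the first claim.

Suppose that $c_1,\dots,c_4>0$ for some $\bx$ and $w$. By \eqref{eq:TQ} and $c_2>0$, we have $\|T\|_\HS^2\le1/3$ on the boundary of $B(w,2\ell)$. If this disc contained no eigenvalue, the maximum principle would give $\Tr Q\le1/3$ inside it, contradicting $c_1>0$. So it contains an eigenvalue $\sigma$; let $\br$ be a unit eigenvector. As $\Tr Q^\sigma\ge1$ and $c_4>0$, we have $Z_\bx(\sigma)>s-\theta$.

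Since $c_3>0$, the other singular values $\lambda$ of $X-\sigma$ satisfy $\lambda^2+\eta^2\ge\eta'^2$, where $\eta'=\eta\theta^{-1/2}\le N^{-1}$. For them $\eta^2/(\lambda^2+\eta^2)\le2\theta\eta'^2/(\lambda^2+\eta'^2)$. By \eqref{eq:apriori},
\[
Z_\bx(\sigma)-N|\langle\bx,\br\rangle|^2\le2\theta N\eta'\Im G^\sigma(\ii\eta')_{\hat\bx\hat\bx}\prec\theta.\qedhere
\]
\end{proof}

\subsection{Two-moment comparison and conclusion of the proofs}

We call a function $S$ of $X$ \emph{admissible} if $S=\Phi((Z_i)_{i\in I})$, where $|I|\le N^{100}$, $Z_i=Z_{\bx_i}(z_i)$ with deterministic $z_i\in\dd$ and unit vectors $\bx_i\in\cc^N$, and $\Phi:\rr^I\to\rr$ is smooth and satisfies everywhere
\begin{equation}\label{eq:adm}
\sum_{i_1,\dots,i_k}|\del_{i_1}\cdots\del_{i_k}\Phi|\le N^{k\eps},\qquad1\le k\le20.
\end{equation}
The theorems rest on the next two propositions, proven in Sections~\ref{sec:comp} and~\ref{sec:gin}.

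\begin{prop}\label{prop:comp}
Let $\eps$ be sufficiently small, and let $X,X'$ be any two i.i.d.\ matrices with the same $\beta$. For every $L>0$ and large $N$, uniformly in admissible $S$ and $s\in\rr$,
\[
\pp(S(X)>s)\le(1+N^{-1/400})\,\pp(S(X')>s-N^{-\eps})+N^{-L}.
\]
\end{prop}

\begin{prop}\label{prop:gin}
Let $X$ be a Ginibre matrix, fix $K>0$, and let $1\le s\le K\log N$.
\begin{enumerate}
\item If $\cX$ consists of one unit vector of $\cc^N$, then $\pp(\cU>s)\le N^\eps\big(N\e^{-s}+N^{\beta/2}\e^{-\beta s/2}\big)$.
\item If $\cX\subset\ff^N$ is orthonormal and $\mu:=|\cX|p_\beta(s)\le K$, then
\[
\pp(\cC_s>\theta/2)\ge(1-o(1))(1-\e^{-\mu}),\qquad\pp(\cU>s)\le(1+o(1))(1-\e^{-\mu}).
\]
For the last bound we assume $s\ge(1+\eps)\log N$ if $\beta=1$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:const} and \ref{thm:tail}]
In the definitions of $\cU$ and $\cC_s$, replace the discs and circles by $N^{-10}$-nets. Then replace each $\max_jy_j$ by $\lambda^{-1}\log\sum_j\e^{\lambda y_j}$ with $\lambda=N^{\eps/2}$, and similarly each minimum. Since $Z_\bx$ is $N^3$-Lipschitz, the observables change by $O(\lambda^{-1}\log N)=o(\theta)$. The $k$-th derivatives of a smoothed maximum have absolute sum $O(\lambda^{k-1})$. We compose a bounded number of layers of such functions and of affine maps whose linear coefficients have absolute sum $O(\log N)$, so \eqref{eq:adm} holds by the chain rule. Proposition~\ref{prop:comp} therefore gives, for $S\in\{\cU,\cC_s\}$ and any $t$,
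\begin{equation}\label{eq:transfer}
\pp(S(X)>t)\le(1+o(1))\,\pp(S(X')>t-\theta/2)+N^{-L}.
\end{equation}
Here either of the two matrices may be Ginibre. We denote Ginibre probabilities by $\pp_{\rm G}$ and put $s_+=s+N^{-\eps/5}$. By \eqref{eq:transfer} and Lemma~\ref{lem:sandwich},
\begin{equation}\label{eq:both}
(1-o(1))\pp_{\rm G}(\cC_{s_+}>\theta/2)-2N^{-L}\le\pp(\cM_\cX>s)\le(1+o(1))\pp_{\rm G}(\cU>s-\theta)+2N^{-L}.
\end{equation}

For $C>1$, Proposition~\ref{prop:gin}(i) now yields $\pp(\cM_\bx\ge C^2\log N)\lesssim N^{\eps-\beta(C^2-1)/2}$. As $\eps$ can be taken arbitrarily small, Theorem~\ref{thm:const}(i) follows.

For Theorem~\ref{thm:tail} take $\eps<\kappa/2$ and $L>K$. Passing to subsequences, we may assume that $\mu=|\cX|p_\beta(s)$ is bounded or tends to infinity. In the first case \eqref{eq:tail} follows from \eqref{eq:both} and Proposition~\ref{prop:gin}(ii), because $\mu\ge N^{-K}$ and $p_\beta(s+o(1))=(1+o(1))p_\beta(s)$. In the second case the upper bound is trivial. For the lower bound, increase $s$ until $\mu$ equals an arbitrarily large constant, and apply the first case.

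Finally, Theorem~\ref{thm:const}(ii) follows from the lower bound in \eqref{eq:tail}, since $p_\beta(C^2\log N)=N^{-\beta(C^2-1)/2+o(1)}$.
\end{proof}

\section{Proof of Proposition \ref{prop:comp}}\label{sec:comp}

Besides \eqref{eq:apriori} we need one a priori estimate, which is proven in Appendix~\ref{app:overlap}. It expresses that left and right singular vectors with small singular values are almost orthogonal. Let $J=\sum_a\be_a\be_{N+a}^*$ and $h^z=N^{-1}\Tr YR=\Av_aG^z_{a\hat a}$.

\begin{lem}\label{lem:overlap}
For $z,z'\in\dd$ and deterministic unit vectors $\bu,\bv$,
\begin{equation}\label{eq:overlap}
N^{-1}|(G^zJG^{z'})_{\bu\bv}|+N^{-1}|(G^zJ^*G^{z'})_{\bu\bv}|+|h^z+z|\prec N^{2\eps-1/120}.
\end{equation}
\end{lem}

For $t\in[0,1]$ let $X^t$ be the i.i.d.\ matrix whose entry law is the mixture of those of $X$ and $X'$ with weights $t$ and $1-t$. It satisfies Definition~\ref{def:model} uniformly in $t$. Put $P(s)=\sup_t\pp(S(X^t)>s)$ and $\delta=N^{-2\eps}$. Choose a smooth $\phi:\rr\to[0,1]$ which equals $0$ on $(-\infty,s-\delta]$ and $1$ on $[s,\infty)$, with $|\phi^{(k)}|\lesssim\delta^{-k}$. Set
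\[
\Psi=\phi\circ\Phi,\qquad F=\Psi((Z_i)_i)=\phi(S),\qquad\cE=N^{C\eps}P(s-2\delta)+N^{-L},
\]
where $C$ is an absolute constant that may increase from line to line. We will show that
\begin{equation}\label{eq:goal}
\Big|\frac{\mathrm d}{\mathrm dt}\ee F(X^t)\Big|\lesssim N^{-1/200}\cE.
\end{equation}
For small $\eps$ this gives $P(s)\le\pp(S(X')>s-\delta)+N^{-1/300}P(s-2\delta)+N^{-L}$ for all $s$. Iterating $\lceil300L\rceil$ times proves the proposition, as $L$ is arbitrary. In the rest of this section we fix $t$ and write $X$ for $X^t$.

\subsection{Expansions}

Let $\mathcal V$ consist of the coordinate vectors of $\cc^{2N}$, the $\hat\bx_i$, and their conjugates. By an \emph{entry} of the resolvent we mean $G^z_{\bu\bv}$ with $\bu,\bv\in\mathcal V$ and $z\in\{z_i,\bar z_i:i\in I\}$. Let $\Omega$ be the event that $\max|X_{ab}|\le N^{\eps-1/2}$, all entries are bounded by $N^{2\eps}$, and the left side of \eqref{eq:overlap} is at most $N^{-1/200}$ for all these vectors and spectral parameters. It holds with overwhelming probability.

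We call a function \emph{tame} if it has the form
\[
f=\sum_{k=1}^{20}\sum_{i_1,\dots,i_k}\Psi_{i_1\dots i_k}\,P_{i_1\dots i_k},
\]
where $\Psi_{i_1\dots i_k}$ are the partial derivatives of $\Psi$ at $(Z_i)$, and the $P_{i_1\dots i_k}$ are polynomials in the entries whose degrees, coefficients and numbers of terms are bounded. A \emph{monomial} $\sm$ is a nonempty product of operators $\del_{pq}$ and $\dbar_{pq}$. Since
\begin{equation}\label{eq:dG}
\del_{ab}G_{\bu\bv}=-G_{\bu a}G_{\hat b\bv}-\mathbf 1_{\beta=1}G_{\bu\hat b}G_{a\bv},
\end{equation}
and $\dbar_{ab}G_{\bu\bv}=-G_{\bu\hat b}G_{a\bv}$ for $\beta=2$, all the functions $\sm F$ occurring below are tame.

On $\Omega$, replace one $X_{ab}$ by any value of modulus at most $N^{\eps-1/2}$. By the resolvent identity every entry, and therefore $S$, changes by at most $N^{C\eps-1/2}\le\delta$. So a tame function is bounded at the modified matrix by $N^{C\eps}\mathbf 1(S(X)>s-2\delta)$. Tame functions are also deterministically bounded by a power of $N$. Hence the expected supremum of a tame function over these modifications is at most $\cE$. This controls the remainders of all Taylor expansions in a single matrix element. In particular, for tame $f$ we have the cumulant expansion
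\begin{equation}\label{eq:cum}
\ee X_{ab}f=\frac1N\ee\dbar_{ab}f+N^{-3/2}\sum_{j=0}^2c_j\,\ee\del_{ab}^j\dbar_{ab}^{2-j}f+O(N^{-2}\cE),\qquad c_j=O(1).
\end{equation}

The derivative in \eqref{eq:goal} is a sum over $(a,b)$ of the difference of two expectations of $F$, in which $X_{ab}$ is given one or the other of the two entry laws. Expand both around $X_{ab}=0$, with a remainder of fifth order. The terms of order at most two cancel. In the terms of order three and four, restore the original random value of $X_{ab}$. Since $\ee X_{ab}=0$, this changes the expectation of a tame function by $O(\cE/N)$. We obtain
\begin{equation}\label{eq:interp}
\Big|\frac{\mathrm d}{\mathrm dt}\ee F\Big|\lesssim N^{1/2}\sum_{j=0}^3\big|\Av_{a,b}\ee\del_{ab}^j\dbar_{ab}^{3-j}F\big|+\sum_{j=0}^4\big|\Av_{a,b}\ee\del_{ab}^j\dbar_{ab}^{4-j}F\big|+N^{-1/2}\cE.
\end{equation}
Thus \eqref{eq:goal} will follow from Lemmas~\ref{lem:third} and~\ref{lem:fourth}. We write $\Av'$ for the average over distinct $a,b,c,d\in[N]$. For expectations of tame functions it differs from the unrestricted average by $O(\cE/N)$.

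\subsection{Rotations and the third order term}

For an antihermitian matrix $A$ over $\ff$, let $\cL_Af(X)=\frac{\mathrm d}{\mathrm d\tau}f(\e^{\tau A}X\e^{-\tau A})|_{\tau=0}$. We write $\cL_{ac}$ if $A=\be_a\be_c^*-\be_c\be_a^*$ and, in the complex case, $\cL_a$ if $A=\ii\be_a\be_a^*$. If $\del_B$ is the derivative in the direction of a matrix $B$, then $[\del_B,\cL_A]=\del_{[A,B]}$. This has two consequences.
\begin{itemize}
\item The commutator $[\sm,\cL_{ac}]$ is the sum of all expressions obtained from $\sm$ by changing one index $c$ to $a$, or by changing one index $a$ to $c$ and reversing the sign.
\item If $a$ occurs in $\sm$ only as a row index or only as a column index, then $[\sm,\cL_a]=\pm\ii k\sm$. Here $k$ is the number of its occurrences in factors $\del$ minus the number in factors $\dbar$.
\end{itemize}
Let $\tn f$ be the maximum of $\ee|\sm f|$ over all monomials of degree at most $9$. Then $\tn F\le\cE$.

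\begin{lem}\label{lem:rot}
Let $\cL$ be $\cL_{ac}$ or $\cL_a$. For tame $f$,
\begin{equation}\label{eq:rot1}
\ee\cL f=N^{-3/2}\sum_\sn c_\sn\,\ee\,\sn f+O(\cE/N).
\end{equation}
The sum runs over $O(N)$ monomials of degree three, $c_\sn=O(1)$, and any given index other than $a,c$ occurs in only $O(1)$ of them. Moreover, $\cL F$ is tame and
\begin{equation}\label{eq:rot2}
\Av'\tn{\cL F}\lesssim N^{-1/2}\cE,\qquad\Av'\tn{\cL_{bd}\cL_{ac}F}\lesssim N^{-1}\cE.
\end{equation}
\end{lem}

\begin{proof}
In the real coordinates $(y_p)$ of $X$ we have $\cL=\sum_{p,q}K_{pq}y_q\,\del/\del y_p$. The matrix $K$ has $O(N)$ nonzero elements, all bounded, and it involves only the rows and columns $a,c$ of $X$. It is antisymmetric because conjugation preserves $\|X\|_\HS$. Apply \eqref{eq:cum} to each term. The covariance of $(y_p)$ is a multiple of the identity, so the leading terms add up to a multiple of $\sum K_{pq}\,\ee\,\del^2f/\del y_p\del y_q=0$. This proves \eqref{eq:rot1}.

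Since $Q^z$ transforms by conjugation,
\[
\cL_A\langle\bx,Q^z\bx'\rangle=-\langle A\bx,Q^z\bx'\rangle-\langle\bx,Q^zA\bx'\rangle.
\]
Thus $\cL Z_i$ is a combination of at most four entries, with coefficients bounded by $|\bx_i(a)|+|\bx_i(c)|$. On $\Omega$ it follows that, for every $\sm$ of degree at most $9$,
\[
|\sm\cL F|\le N^{C\eps}\sum_{k\le10}\sum_{i_1,\dots,i_k}|\Psi_{i_1\dots i_k}|\big(|\bx_{i_1}(a)|+|\bx_{i_1}(c)|\big).
\]
The derivatives of $\Psi$ do not depend on $a,c$, and $\Av_a|\bx_i(a)|\le N^{-1/2}$. This gives the first bound in \eqref{eq:rot2}. The generator of $\cL_{bd}$ annihilates $\be_a$ and $\be_c$. So each term of $\sm\cL_{bd}\cL_{ac}F$ carries a second factor $|\bx_j(b)|+|\bx_j(d)|$, with $j\in\{i_1,\dots,i_k\}$, and the second bound follows.
\end{proof}

\begin{lem}\label{lem:third}
If $\sm=\del_{ab}^j\dbar_{ab}^{3-j}$, then $|\Av'\ee\,\sm F|\lesssim\cE/N$.
\end{lem}

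\begin{proof}
Call a monomial \emph{$ac$-odd} if the total number $k$ of occurrences of $a$ and $c$ in it is odd. On these $k$ positions, $[\,\cdot\,,\cL_{ac}]$ acts as the generator of plane rotations on $(\cc^2)^{\otimes k}$. Its eigenvalues are odd multiples of $\ii$, so it is invertible. Hence every $ac$-odd monomial equals $[\sm',\cL_{ac}]$, where $\sm'$ is a bounded combination of monomials obtained from it by exchanging some of the indices $a$ and $c$.

Apply this to $\sm$, with $a,b,c,d$ distinct. By \eqref{eq:rot1},
\begin{equation}\label{eq:odd}
\ee\,\sm F=\ee\,\sm'\cL_{ac}F-N^{-3/2}\sum_\sn c_\sn\,\ee\,\sn\sm'F+O(\cE/N).
\end{equation}
The monomials in $\sm'$ are $bd$-odd, and so are those in $\sn\sm'$ for all but $O(1)$ of the $\sn$. For a $bd$-odd monomial $\mathsf p$ of degree at most $6$ and $f\in\{F,\cL_{ac}F\}$, the argument leading to \eqref{eq:odd} gives
\[
|\ee\,\mathsf pf|\lesssim\tn{\cL_{bd}f}+N^{-1/2}\tn f+\cE/N.
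\]
Inserting this in \eqref{eq:odd}, we find
\[
|\ee\,\sm F|\lesssim\tn{\cL_{bd}\cL_{ac}F}+N^{-1/2}\big(\tn{\cL_{ac}F}+\tn{\cL_{bd}F}\big)+\cE/N.
\]
Now average and use \eqref{eq:rot2}.
\end{proof}

\subsection{The fourth order term}

\begin{lem}\label{lem:fourth}
If $\sm=\del_{ab}^j\dbar_{ab}^{4-j}$, then $|\Av'\ee\,\sm F|\lesssim N^{-1/200}\cE$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to paired indices.} By Lemma~\ref{lem:rot}, $\Av'\ee[\sm',\cL]F=O(N^{-1/2}\cE)$ for every monomial $\sm'$ of degree four in $a,b,c,d$ and every generator $\cL$ acting on these indices. We may therefore work modulo such commutators.

Let $\sm'$ be $\sm$ with its first index $a$ changed to $c$. Then $\sm-[\sm',\cL_{ac}]$ is a sum of three monomials, each with two row indices $a$ and two row indices $c$. Repeat this for the column indices, using $\cL_{bd}$. We arrive at monomials in which each of $a,b,c,d$ occurs twice. If $\beta=2$, such a monomial is a multiple of a commutator with one of $\cL_a,\dots,\cL_d$, unless each index occurs once in a $\del$ and once in a $\dbar$. Up to relabeling, for both values of $\beta$ it remains to bound
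\[
\mathrm I=\Av_{a,b,c,d}\ee\,\dbar_{ab}\del_{ab}\dbar_{cd}\del_{cd}F,\qquad
\mathrm{II}=\Av_{a,b,c,d}\ee\,\dbar_{ab}\del_{cb}\dbar_{cd}\del_{ad}F.
\]

\emph{Step 2: the term $\mathrm I$.} Let $\cD_{ca}=\sum_bX_{ab}\del_{cb}$. For tame $f$ not depending on $b$, \eqref{eq:cum} gives
\begin{equation}\label{eq:stein}
\Av_b\ee\,\dbar_{ab}\del_{cb}f=\ee\,\cD_{ca}f+O(N^{-1/2}\cE).
\end{equation}
From \eqref{eq:dG} and $H^zG=GH^z=1+\ii\eta G$ we compute, for $G=G^z$,
\begin{equation}\label{eq:DG}
\cD_{ca}G_{\bu\bv}=-G_{\bu c}\big(\bv(a)+\ii\eta G_{a\bv}+zG_{\hat a\bv}\big)-\mathbf 1_{\beta=1}\big(\overline{\bu(a)}+\ii\eta G_{\bu a}+\bar zG_{\bu\hat a}\big)G_{c\bv}.
\end{equation}
Take $c=a$ and average over $a$, with $\bu,\bv$ fixed. On $\Omega$ the terms containing $\bv(a)$, $\bu(a)$ or $\eta$ are $O(N^{C\eps-1/2})$. The other two are bounded multiples of $N^{-1}(GJG)_{\bu\bv}$ and $N^{-1}(GJ^*G)_{\bu\bv}$. Therefore every entry satisfies
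\begin{equation}\label{eq:dil}
|\Av_a\cD_{aa}G_{\bu\bv}|\lesssim N^{-1/200}\qquad\text{on }\Omega.
\end{equation}
The function $\dbar_{cd}\del_{cd}F$ depends on $X$ only through entries. By \eqref{eq:stein}, \eqref{eq:dil} and the chain rule, $|\mathrm I|\lesssim N^{-1/200}\cE$.

\emph{Step 3: the term $\mathrm{II}$.} By \eqref{eq:stein} we must compute $\Av_a\cD_{ca}f_a$, where
\[
f_a=\dbar_{cd}\sum_i\Psi_i\,\del_{ad}Z_i.
\]
Each term of $f_a$ depends on $a$ through exactly one vector $\be_a$, which we call marked. It sits in an entry $G^{z_i}_{\bu a}$ or, only if $\beta=1$, in an entry $G^{z_i}_{a\bv}$. Apply \eqref{eq:DG} and the chain rule, and average over $a$ on the event $\Omega$. The terms containing $\eta$ are negligible. For each of the two brackets in \eqref{eq:DG} there are two cases.

Suppose first that the vector $\bv$ (or $\bu$) in the bracket is not the marked one. Its $a$-th coordinate then contributes $O(N^{-1/2})$ on average. The factor $G_{\hat a\bv}$ (or $G_{\bu\hat a}$) is averaged against the different factor which contains the marked vector, and no other factor depends on $a$. The result is one of the first two quantities in \eqref{eq:overlap}, and so is at most $N^{-1/200}$. For $\beta=1$ we use here that $(G^z)^\tp=G^{\bar z}$.

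Suppose next that it is the marked vector. Then the effect is to replace the marked $\be_a$ by $\be_c$, and to multiply by $-(1+z_iG^{z_i}_{\hat aa})$ or by $-(1+\bar z_iG^{z_i}_{a\hat a})$. Since $|h^{z_i}+z_i|\le N^{-1/200}$, both factors have average $-(1-|z_i|^2)+O(N^{-1/200})$.

Altogether,
\[
\mathrm{II}=-\Av_{c,d}\ee\,\dbar_{cd}\sum_i(1-|z_i|^2)\Psi_i\,\del_{cd}Z_i+O(N^{-1/200}\cE).
\]
We use \eqref{eq:cum} once more, to replace $\dbar_{cd}$ by $NX_{cd}$, and obtain
\[
\mathrm{II}=-\ee\sum_i(1-|z_i|^2)\Psi_i\,\Av_c\cD_{cc}Z_i+O(N^{-1/200}\cE).
\]
By \eqref{eq:dil} this is $O(N^{-1/200}\cE)$.
\end{proof}

This proves \eqref{eq:goal} and with it Proposition~\ref{prop:comp}.

\section{Proof of Proposition \ref{prop:gin}}\label{sec:gin}

In this section $X$ is a Ginibre matrix. We first prove a slightly lossy bound which is valid in every disc $B_w$. We then show that most discs see a single eigenvector, and finally prove a Poisson approximation for these eigenvectors.

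\subsection{Preliminaries}

The spectrum is almost surely simple. Let $\br_\sigma$ be a unit eigenvector for $\sigma$, chosen in $\ff^N$ if $\sigma\in\Sigma:=\Spec(X)\cap\ff$. Put $m_2=N$ and $m_1=\sqrt{2N/\pi}$. Let $\cW_0=\cW$ if $\beta=2$, and $\cW_0=\{w\in\cW:|\Im w|\le2N^{-1/2+\alpha/2}\}$ if $\beta=1$. Then
\begin{equation}\label{eq:count}
|\cW|\lesssim N^{1+2\alpha},\qquad|\cW_0|\lesssim N^{5\alpha/2}m_\beta.
\end{equation}
The next two lemmas are proven in Appendices~\ref{app:sing} and~\ref{app:eig}.

\begin{lem}\label{lem:sing}
\begin{enumerate}
\item Uniformly in $z$, $\ee\|T(z)\|_\HS^{1/2}\lesssim N^{-\eps/2}$, and $\log\det(1+TT^*)$ has bounded moments of all orders.
\item With overwhelming probability $\Tr Q^z\le\sqrt{\log N}$ for all $z\in\dd$.
\item If $\beta=1$, then with overwhelming probability $\|Q^z+\overline{Q^z}\|\le1+N^{-\alpha/5}$ for all $z\in\dd$ with $|\Im z|\ge N^{-1/2+\alpha/2}$.
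\end{enumerate}
\end{lem}

\begin{lem}\label{lem:eig}
\begin{enumerate}
\item $\ee\big||\Sigma|-m_\beta\big|=o(m_\beta)$.
\item The expected number of $w\in\cW_0$ for which $B(w,3\ell)$ contains at least two eigenvalues is $O(N^{-\alpha}m_\beta)$.
\item For fixed $\gamma\in(0,1/2)$, the expected number of pairs $\sigma\ne\sigma'$ in $\Sigma$ with $|\langle\br_\sigma,\br_{\sigma'}\rangle|>1-\gamma$ is $O(\gamma m_\beta)$. With overwhelming probability, $\sqrt N|\sigma-\sigma'||\langle\br_\sigma,\br_{\sigma'}\rangle|\le\log N$ for all $\sigma,\sigma'\in\Sigma$.
\item If $\beta=1$, the expected number of non-real eigenvalues $\sigma\in\dd$ with $|\br_\sigma^\tp\br_\sigma|>t$ is $O(\sqrt N(1-t)/t)$, uniformly in $t\in(0,1)$.
\end{enumerate}
\end{lem}

Let $U$ be an independent Haar orthogonal ($\beta=1$) or unitary ($\beta=2$) matrix. Since $U^*XU$ has the law of $X$, we may replace each $\bx\in\cX$ by $U\bx$ in the definitions of $\cU$ and $\cC_s$. We write $\pp_U$ for the probability given $X$, and set
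\[
\zeta_{\sigma,\bx}:=\sqrt N\langle\br_\sigma,U\bx\rangle.
\]
For a bounded number of orthonormal $\bx_j\in\ff^N$, the Gram--Schmidt procedure gives a coupling with independent standard Gaussian vectors $\bg_j\in\ff^N$ such that
\begin{equation}\label{eq:GS}
\sqrt NU\bx_j=\sum_{k}\big(\delta_{jk}+O_\prec(N^{-1/2})\big)\bg_k.
\end{equation}
In particular, if $A$ is independent of $U$ and $\bx\in\cc^N$ is a unit vector, then
\begin{equation}\label{eq:haar}
\sqrt N\|AU\bx\|\le\|A\|_\HS\log N\quad\text{with overwhelming probability}.
\end{equation}
Moreover, for $\bx\in\ff^N$ and each $p>0$, the equivalence of Gaussian moments gives
\begin{equation}\label{eq:haarp}
\ee_U\big(\sqrt N\|AU\bx\|\big)^p\asymp\|A\|_\HS^p.
\end{equation}

\subsection{A bound in every disc}

\begin{lem}\label{lem:any}
Fix $\xi,K>0$. With overwhelming probability, $X$ is such that for all $w\in\cW$, all unit $\bx\in\cc^N$ and all $0\le s\le K\log N$,
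\[
\pp_U\Big(\max_{z\in B_w}Z_{U\bx}(z)>s\Big)\le N^\xi\times\begin{cases}\e^{-\beta s/2},&w\in\cW_0,\\\e^{-s},&w\notin\cW_0.\end{cases}
\]
\end{lem}

\begin{proof}
\emph{Step 1: a holomorphic curve.} Let $P^z$ be the orthogonal projection of $\cc^{2N}$ onto the range of the $2N\times N$ matrix $\binom{\eta I}{X-z}$. Its upper left block is $Q^z$, so $Z_{U\bx}(z)=N\|P^z(U\bx,0)\|^2$. Let $\omega(z)$ be the wedge product of the columns of this matrix. It is a polynomial in $z$, and $\|\omega(z)\|^2=\det(Y^*Y+\eta^2)$. We view $\omega$ as a holomorphic curve in projective space, with the Fubini--Study distance $\mathsf d$. If $\vartheta_j$ are the principal angles between the ranges of $P^z$ and $P^{z'}$, then $\cos\mathsf d(\omega(z),\omega(z'))=\prod_j\cos\vartheta_j$. Hence, as long as this distance is at most $1$,
\begin{equation}\label{eq:angles}
\|P^z-P^{z'}\|_\HS^2=2\sum_j\sin^2\vartheta_j\le-4\log\cos\mathsf d(\omega(z),\omega(z'))\lesssim\mathsf d(\omega(z),\omega(z'))^2.
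\end{equation}

The metric induced by $\omega$ is $\del_z\del_{\bar z}\log\|\omega\|^2\,|\mathrm dz|^2$. Let $\mathcal A$ be the area of $B(w,2\ell)$ in this metric. Choose a smooth $f\ge0$ which equals $1$ on $B(w,2\ell)$, is supported in $B(w,3\ell)$, and has $\|\del_z\del_{\bar z}f\|_{L^1}\lesssim1$. As $\|\omega\|^2=|\det Y|^2\det(1+TT^*)$,
\[
\mathcal A\le\pi\sum_{\sigma}f(\sigma)+\int|\del_z\del_{\bar z}f|\log\det(1+TT^*)\,\mathrm d^2z\prec1,
\]
by Theorem~\ref{thm:known}(iii), Lemma~\ref{lem:sing}(i) and Minkowski's inequality.

\emph{Step 2: nets.} By Cauchy--Schwarz there is a circle around $w$, of radius between $\ell$ and $2\ell$, whose image $\Gamma$ has length $O(\sqrt{\mathcal A})$. For small $\delta$ consider a maximal $4\delta$-separated subset of $\omega(B_w)$. At most $O(1+\sqrt{\mathcal A}/\delta)$ of its points lie within $\delta$ of $\Gamma$. The $\delta$-balls around the other points are disjoint and do not meet $\Gamma$. We use Lelong's inequality \cite[\S15]{Chirka}: a holomorphic curve which passes through the center of a small ball of radius $\delta$, and whose boundary lies outside the ball, has area at least $c\delta^2$ inside it, with $c$ independent of the dimension. So there are $O(\mathcal A/\delta^2)$ of these other points. By \eqref{eq:angles}, the set $\{P^z:z\in B_w\}$ has a $\delta$-net for $\|\cdot\|_\HS$ of cardinality $O((1+\mathcal A)\delta^{-2})$.

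\emph{Step 3: chaining.} Take such nets $\mathcal N_j\subset B_w$ for $\delta_j=2^{-j}/\log N$, $0\le j\le\log_2N$. Link each point of $\mathcal N_{j+1}$ to a closest point of $\mathcal N_j$. There are polynomially many links. By \eqref{eq:haar}, with overwhelming probability $Z_{U\bx}^{1/2}$ changes by at most $2^{-j}$ along each link of level $j$. Between any $z\in B_w$ and the finest net it changes by $o(1)$ deterministically. Hence, with overwhelming probability,
\[
\max_{B_w}Z_{U\bx}^{1/2}\le\max_{\mathcal N_0}Z_{U\bx}^{1/2}+3,\qquad\text{where }|\mathcal N_0|\prec1.
\]

It remains to consider one point $z$. If $\beta=2$, then $Z_{U\bx}^{1/2}=\|Q^{1/2}\bg_1\|+O_\prec(N^{-1/2})$ by \eqref{eq:GS}. The main term is $1$-Lipschitz in $\bg_1$, and its mean is at most $(\log N)^{1/4}$ by Lemma~\ref{lem:sing}(ii). By Gaussian concentration it exceeds $\sqrt s-4$ with probability at most $N^{o(1)}\e^{-s}$.

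If $\beta=1$, multiply $\bx$ by a phase so that its real and imaginary parts are orthogonal, with norms $\kappa_1$ and $\kappa_2$. The main term is now $\|Q^{1/2}(\kappa_1\bg_1+\ii\kappa_2\bg_2)\|$. Its mean obeys the same bound, and its Lipschitz constant in $(\bg_1,\bg_2)$ is at most $(\Lambda/2)^{1/2}$, where $\Lambda=\max\{1,\|Q+\bar Q\|\}$. The probability is thus at most $N^{o(1)}\e^{-s/\Lambda}$. We always have $\Lambda\le2$, and $\Lambda=1+o(1)$ for $w\notin\cW_0$ by Lemma~\ref{lem:sing}(iii).
\end{proof}

\subsection{Good discs}

Call $w\in\cW$ \emph{good} if $B(w,3\ell)$ contains at most one eigenvalue and the mean of $\|T\|_\HS^{1/2}$ over its boundary is at most $N^{-\eps/4}$. Otherwise call it \emph{bad}. By Lemma~\ref{lem:sing}(i), the second condition fails with probability $O(N^{-5\alpha})$. Together with \eqref{eq:count} and Lemma~\ref{lem:eig}(ii), this gives
\begin{equation}\label{eq:bad}
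\ee\,\#\{w\in\cW_0:w\text{ is bad}\}\lesssim N^{-\alpha}m_\beta.
\end{equation}

\begin{lem}\label{lem:good}
Let $\cX\subset\ff^N$ be orthonormal and $1\le s\le K\log N$. With overwhelming probability the following holds for all good $w$ and all $\bx\in\cX$.
\begin{enumerate}
\item If $\max_{B_w}Z_{U\bx}>s$, then $B(w,3\ell)$ contains an eigenvalue $\sigma$ with $|\zeta_{\sigma,\bx}|^2>s-\theta$.
\item If $B_w$ contains an eigenvalue $\sigma$ with $|\zeta_{\sigma,\bx}|^2>s$, then $\cC_s>\theta/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Almost surely no eigenvalue lies on the boundary of $B(w,3\ell)$. Let $\br=\br_\sigma$ if this disc contains an eigenvalue $\sigma$, and $\br=0$ otherwise. Put $\Pi=1-\br\br^*$ and $\zeta=\sqrt N\langle\br,U\bx\rangle$, so that $|\zeta|\prec1$.

The residue of $T$ at $\sigma$ has range $\cc\br$, so $\Pi T$ is holomorphic in the disc. Thus $\|\Pi T\|_\HS^{1/2}$ and $\|(U\bx)^*\Pi T\|^{1/2}$ are subharmonic. On $B(w,2\ell)$ they are at most $5$ times their means over the boundary of $B(w,3\ell)$. By \eqref{eq:haarp} and Minkowski's inequality,
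\[
\max_{B(w,2\ell)}\|\Pi T\|_\HS\lesssim N^{-\eps/2},\qquad\max_{B(w,2\ell)}\sqrt N\|(U\bx)^*\Pi T\|\prec N^{-\eps/2}.
\]
By \eqref{eq:TQ} the same bounds hold for $\|Q^{1/2}\Pi\|_\HS$ and $\sqrt N\|Q^{1/2}\Pi U\bx\|$. Therefore, uniformly on $B(w,2\ell)$,
\begin{equation}\label{eq:rankone}
\Tr Q=\langle\br,Q\br\rangle+O(N^{-\eps})\le1+O(N^{-\eps}),\qquad Z_{U\bx}=|\zeta|^2\Tr Q+O_\prec(N^{-\eps/2}).
\end{equation}
This proves (i).

In the situation of (ii), \eqref{eq:rankone} gives $c_3,c_4>\theta/2$, and $\Tr Q^\sigma\ge1$ gives $c_1\ge1/2$. The function $(z-\sigma)T(z)$ is holomorphic in $B(w,3\ell)$, and $|z-\sigma|\ge\ell$ when $|z-w|=2\ell$. The same subharmonicity argument gives $\|T\|_\HS\lesssim N^{-\eps/2}$ on this circle, so $c_2\ge1/5$.
\end{proof}

\subsection{Poisson approximation and conclusion}

Fix $\gamma\in(0,1/2)$. Let $\Sigma_\gamma$ be the set of $\sigma\in\Sigma$ which lie in $B_w$ for some good $w$ and satisfy $|\langle\br_\sigma,\br_{\sigma'}\rangle|\le1-\gamma$ for all other $\sigma'\in\Sigma$. By \eqref{eq:bad}, Theorem~\ref{thm:known}(ii)--(iii) and Lemma~\ref{lem:eig}(iii),
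\begin{equation}\label{eq:discard}
\ee|\Sigma\setminus\Sigma_\gamma|\le(C\gamma+o(1))m_\beta.
\end{equation}

\begin{lem}\label{lem:poisson}
Let $\cX\subset\ff^N$ be orthonormal, $1\le s\le K\log N$ and $\mu=|\cX|p_\beta(s)\le K$. For $\Sigma'=\Sigma_\gamma$ and for $\Sigma'=\Sigma$,
\[
\Big|\pp\Big(\max_{\sigma\in\Sigma',\,\bx\in\cX}|\zeta_{\sigma,\bx}|^2>s\Big)-(1-\e^{-\mu})\Big|\le(C\gamma+o(1))\mu.
\]
\end{lem}

\begin{proof}
The condition $\mu\le K$ forces $s\ge\frac12\log N$. Let $q=\pp(|g|^2>s)$ for a standard Gaussian $g\in\ff$. Then $p_\beta(s)=(1+o(1))m_\beta q$. Condition on $X$, and assume for now that $|\Sigma|\le2m_\beta$. Put $I=\Sigma_\gamma\times\cX$ and $\mu'=|I|q\le3K$.

Join $(\sigma,\bx)$ and $(\sigma',\bx')$ in $I$ by an edge if $\bx=\bx'$ and $|\langle\br_\sigma,\br_{\sigma'}\rangle|>(\log N)^{-2}$. By Lemma~\ref{lem:eig}(iii) and Theorem~\ref{thm:known}(iii), this graph has maximal degree $O_\prec(1)$. By \eqref{eq:GS}, any bounded number of the $\zeta_{\sigma,\bx}$ agree up to $O_\prec(N^{-1/2})$ with Gaussians of covariance $\delta_{\bx\bx'}\langle\br_\sigma,\br_{\sigma'}\rangle$.

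We will use the following observation. Suppose that a covariance matrix of bounded size, with eigenvalues at least $\gamma$, is changed by $O((\log N)^{-2})$. Then its square root changes by the same order. So for any $L$ the two Gaussian vectors can be coupled to differ by $O((\log N)^{-3/2})$ with probability $1-N^{-L}$. For our events this amounts to replacing $s$ by $s+o(1)$.

Fix $k$ and consider $k$ distinct points of $I$. If they span no edge, then by the observation all $k$ variables $|\zeta|^2$ exceed $s$ with probability $(1+o(1))q^k$. Otherwise they form $j<k$ connected components, and there are $O_\prec(|I|^j)$ such tuples. Keep one point from each component, together with one neighbor of one of them. The covariance matrix of the adjacent pair has eigenvalues in $[\gamma,2-\gamma]$. So the sum of the two squared moduli exceeds $2s$ with probability $O(s\,\e^{-\beta s/(2-\gamma)})=O(qN^{-\gamma/10})$. By the observation, the tuple contributes $O(q^jN^{-\gamma/10})$.

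Hence the $k$-th factorial moment of the number of exceedances is $\mu'^k+o(\mu')$. The Bonferroni inequalities give
\[
\pp_U\Big(\max_I|\zeta_{\sigma,\bx}|^2>s\Big)=1-\e^{-\mu'}+o(\mu).
\]
By Lemma~\ref{lem:eig}(i) and \eqref{eq:discard}, $\ee|\mu'-\mu|\le(C\gamma+o(1))\mu$. By a union bound and the same two estimates, the event $|\Sigma|>2m_\beta$ contributes $o(\mu)$, and the set $\Sigma\setminus\Sigma_\gamma$ contributes at most $(C\gamma+o(1))\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gin}]
Part (i) follows by summing Lemma~\ref{lem:any} over $w$ and using \eqref{eq:count}.

In part (ii) we have $\mu\lesssim1-\e^{-\mu}$. The bound on $\cC_s$ follows from Lemma~\ref{lem:good}(ii) and Lemma~\ref{lem:poisson} with $\Sigma'=\Sigma_\gamma$, on letting $N\to\infty$ and then $\gamma\to0$.

We turn to $\cU$. By Lemma~\ref{lem:any} with $\xi=\alpha/2$ and by \eqref{eq:bad}, the bad $w\in\cW_0$ contribute $O(|\cX|N^{-\alpha/2}m_\beta\e^{-\beta s/2})=o(\mu)$. If $\beta=1$, the points $w\notin\cW_0$ contribute $O(|\cX|N^{1+3\alpha}\e^{-s})$, which is $o(\mu)$ because $s\ge(1+\eps)\log N$.

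For good $w$ we use Lemma~\ref{lem:good}(i). By Lemma~\ref{lem:poisson} with $\Sigma'=\Sigma$ and $\gamma\to0$, the eigenvalues in $\Sigma$ contribute $(1+o(1))(1-\e^{-\mu})$. Only the non-real eigenvalues in the case $\beta=1$ remain. Let $\tau_\sigma=|\br_\sigma^\tp\br_\sigma|$. The real and imaginary parts of $\langle\br_\sigma,\bg\rangle$ have a covariance matrix with eigenvalues $(1\pm\tau_\sigma)/2$. Thus $\pp_U(|\zeta_{\sigma,\bx}|^2>s-\theta)\lesssim\e^{-s/(1+\tau_\sigma)}$. We bound the terms with $\tau_\sigma\le1/s$ trivially and use Lemma~\ref{lem:eig}(iv) for the others:
\[
\ee\sum_{\sigma\in\dd\setminus\rr}\e^{-s/(1+\tau_\sigma)}\lesssim N\e^{-s}+\sqrt N\int_{1/s}^1\frac{1-t}t\,s\,\e^{-s/(1+t)}\,\mathrm dt\lesssim N\e^{-s}+\frac{\sqrt N}s\e^{-s/2}.
\]
In the last step we used $1/(1+t)\ge1/2+(1-t)/4$. The right side is $o(p_1(s))$, which completes the proof.
\end{proof}

\appendix

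\section{Overlaps of left and right singular vectors}\label{app:overlap}

We prove Lemma~\ref{lem:overlap}. Stronger overlap bounds are known in the bulk \cite{CEHS} and at the edge \cite{OsO}. We need only a small power of $N$, but uniformly in $z$, and give a direct proof.

In Steps 1--3 we take $\eta=\eta_1:=N^{-3/5}$, and $z$ is within distance $2\eta_1$ of $\dd$. Then $\rho\gtrsim N^{-1/5}$ and $\nu:=N\eta\rho\gtrsim N^{1/5}$. Let $g=\eta N^{-1}\Tr R$ and $h=N^{-1}\Tr YR$. By Theorem~\ref{thm:known}(i) and $1-u\le\eta/\rho$,
\begin{equation}\label{eq:A1}
|g-\rho|+|h+zu|\prec\frac1{N\eta},\qquad\Tr Q\prec\nu,\qquad|h+z|\prec N^{-1/5}\rho.
\end{equation}

\emph{Step 1: deterministic bounds.} Let $V^{z,z'}=(\tilde Q^z)^{1/2}(Q^{z'})^{1/2}$, $W^z=\|V^{z,z}\|_\HS^2=\Tr\tilde QQ$, and $t=|z-z'|/\eta$. Comparing the quadratic forms $\|(X-z)\bv\|^2+\eta^2\|\bv\|^2$ for $z$ and $z'$, we get $Q^{z'}\le2(1+t^2)Q^z$. The same holds for $\tilde Q$. Also,
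\[
(z'-z)V^{z,z'}=(\tilde Q^z)^{1/2}\big[(X-z)-(X-z')\big](Q^{z'})^{1/2},
\]
where $(\tilde Q^z)^{1/2}(X-z)$ and $(X-z')(Q^{z'})^{1/2}$ have norm at most $\eta$. Consequently
\begin{equation}\label{eq:A2}
\|V^{z,z'}\|_\HS^2\le2(1+t^2)W^z,\quad t\|V^{z,z'}\|\le2,\quad t\|V^{z,z'}\|_\HS\le\sqrt{\Tr Q^z}+\sqrt{\Tr Q^{z'}}.
\end{equation}
Differentiation gives $W^z=-N\eta^2\del_zh$, and \eqref{eq:mde} gives $|\del u/\del|z|^2|\le u^2\le1$. We have $W^z\le16W^w$ for $|w-z|\le\eta$. Averaging over $w$ against a smooth bump function on $B(z,\eta)$ and integrating by parts, we get
\begin{equation}\label{eq:A3}
W^z\lesssim N\eta^2+N\eta\max_{|w-z|\le\eta}|h^w+wu^w|.
\end{equation}
By \eqref{eq:A1}, $W^z\prec1$. Then \eqref{eq:A2} gives $\|V^{z,z'}\|_\HS\prec\min\{1+t,\sqrt\nu/t\}\lesssim\nu^{1/4}$.

\emph{Step 2: a self-consistent equation for $h$.} Put $\psi=\rho/(N\eta)$ and
\[
\Delta:=\frac\eta N\Tr XR+gh=(g+\eta)h+zg.
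\]
We claim that $|\Delta|\prec N^{-1/30}\psi$. Fix $p\ge2$, let $f=\Delta^{p-1}\bar\Delta^p$, and apply the cumulant expansion to $\frac\eta N\sum_{a,b}\ee X_{ab}R_{ba}f$. Since $\dbar_{ab}R_{ba}=-R_{bb}(YR)_{aa}-\mathbf 1_{\beta=1}(RY^*)_{ba}R_{ba}$, the term $gh$ cancels and
\begin{equation}\label{eq:A4}
\ee|\Delta|^{2p}=-\mathbf 1_{\beta=1}\frac\eta{N^2}\ee\big[\Tr(RY^*R^\tp)f\big]+\frac\eta{N^2}\sum_{a,b}\ee\big[R_{ba}\dbar_{ab}f\big]+\mathrm{Rem}.
\end{equation}

For $\beta=1$, the matrix $R^\tp$ is $R$ evaluated at $\bar z$, and $RY^*=Y^*\tilde R$. Hence
\[
\frac\eta{N^2}|\Tr RY^*R^\tp|\le\frac{\|V^{z,\bar z}\|_\HS\sqrt{\Tr Q}}{(N\eta)^2}\prec\nu^{-1/4}\psi\lesssim N^{-1/20}\psi.
\]

For the second term, note that $\mathrm d\Tr YR=\Tr(\eta^2R\tilde R\,\mathrm dX)-\Tr(YR\tilde RY\,\mathrm dX^*)$. So the Euclidean gradients with respect to $X$ satisfy
\[
\|\nabla h\|\lesssim\frac{\sqrt{W^z}}{N\eta^2},\qquad\|\nabla g\|\lesssim\frac\eta N\|YR^2\|_\HS\le\frac{\sqrt{\Tr Q}}{N\eta^2}.
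\]
As $\nabla\Delta=(g+\eta)\nabla h+(h+z)\nabla g$, \eqref{eq:A1} yields $\|\nabla\Delta\|\prec N^{-1/10}\rho\sqrt\nu/(N\eta^2)$. Together with $\|R\|_\HS\prec\sqrt\nu/\eta^2$, this gives $\eta N^{-2}\|R\|_\HS\|\nabla\Delta\|\prec N^{-1/10}\psi^2$.

The remainder is bounded by $N^{-5/2}$ times a sum over $a,b$ of expected second derivatives of $\eta R_{ba}f$ in $X_{ab}$. These are evaluated with $X_{ab}$ changed by $O_\prec(N^{-1/2})$, which changes the matrix elements of $G$ by $O_\prec(N^{-1/2})$. Thus all of them remain $O_\prec(1)$, and those in the two diagonal blocks remain $O_\prec(\rho)$. Each term in a derivative of $\eta R_{ba}=-\ii G_{\hat b\hat a}$ has more hatted than unhatted indices. It therefore has a factor from a diagonal block and is $O_\prec(\rho)$. By the Ward identity all derivatives of $g$ and $h$, and hence of $\Delta$, are $O_\prec(\psi)$. Finally, $N^{-1/2}\rho=N^{-1/10}\psi$.

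With $\psi'=N^{-1/30}\psi$, these bounds turn \eqref{eq:A4} into
\[
\ee|\Delta|^{2p}\lesssim N^\xi\sum_{k=1}^3\psi'^k\,\ee(|\Delta|+\psi')^{2p-k}
\]
for every $\xi>0$. The claim follows from the inequalities of Young and Markov.

\emph{Step 3: the overlap bound.} Since $u=\rho/(\rho+\eta)$ and $\eta/\rho^2\lesssim N^{-1/5}$,
\[
h+zu=\frac\Delta{g+\eta}-\frac{z\eta(g-\rho)}{(g+\eta)(\rho+\eta)}=O_\prec\Big(\frac{N^{-1/30}}{N\eta}\Big).
\]
By a net argument this holds simultaneously in $z$. So \eqref{eq:A3} gives $W^z\prec N^{-1/30}$ on $\dd$. By \eqref{eq:A2}, for $z,z'\in\dd$,
\[
\|V^{z,z'}\|\prec\min\{(1+t)N^{-1/60},1/t\}\lesssim N^{-1/120}.
\]

\emph{Step 4: return to $\eta=N^{-1-\eps}$.} The quantities $V$ and $W$ are still evaluated at $\eta_1$. Let $\Pi^z$ be the spectral projection of $H^z$ onto $[-\eta_1,\eta_1]$. Then $\|\Pi^zJ\Pi^{z'}\|\le2\|V^{z,z'}\|$. By the Ward identity and \eqref{eq:apriori},
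\[
\|G^z\bv\|^2\prec N^{1+2\eps},\qquad\|(1-\Pi^z)G^z\bv\|^2\le2\eta_1^{-1}\Im G^z(\ii\eta_1)_{\bv\bv}\prec N^{3/5},
\]
and likewise for $(G^z)^*$. Inserting the projections on both sides of $J$ or $J^*$ bounds the first two terms of \eqref{eq:overlap}.

For the third, let $Y=\sum_j\lambda_j\bu_j\bv_j^*$ be the singular value decomposition, and $q_j=\eta_1^2/(\lambda_j^2+\eta_1^2)$. By Cauchy--Schwarz,
\[
|h(\eta)-h(\eta_1)|\le\frac1N\sum_j\frac{q_j|\langle\bv_j,\bu_j\rangle|}{(\lambda_j^2+\eta^2)^{1/2}}\le\frac{(W^z\Tr R)^{1/2}}N\prec N^{\eps-1/60},
\]
because $\Tr R\prec N^{2+2\eps}$ by \eqref{eq:apriori}. With \eqref{eq:A1} this completes the proof.\qed

\section{Small singular values of Ginibre matrices}\label{app:sing}

\begin{proof}[Proof of Lemma \ref{lem:sing}(i)--(ii)]
We use the standard distance argument, cf.\ \cite{SST,TV}. Delete $k\ge0$ columns of $Y$, and let $d_j$ be the distance from the $j$-th remaining column to the span of the other remaining ones. Then $d_j=\|\Pi Y\be_j\|$, where $\Pi$ is a projection of rank at least $k+1$ which is independent of that column. Thus
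\[
\pp(\sqrt Nd_j\le t)\lesssim t^{k+1}.
\]
In the real case we use here that $(\Pi+\bar\Pi)/2\ge\Pi/2$ has $k+1$ eigenvalues which are at least $1/2$.

For $k=0$ we have $\|\be_1^*Y^{-1}\|=1/d_1$. By conjugation invariance and \eqref{eq:haarp},
\[
\ee\|Y^{-1}\|_\HS^{1/2}\lesssim N^{1/4}\,\ee d_1^{-1/2}\lesssim N^{1/2}.
\]
This is the first claim.

Now let $\lambda_1\le\lambda_2\le\dots$ be the singular values of $Y$, take $k=2p$ with $p\in\mathbb N$, and put $\Xi=\eta^2\sum_{j>k}\lambda_j^{-2}$. Interlacing and the negative second moment identity give $\Xi\le\eta^2\sum_jd_j^{-2}$, so $\ee\,\Xi^p\lesssim N^{-2p\eps}$. Moreover,
\[
\log\det(1+TT^*)\le k\log(1+\|T\|^2)+\Xi,\qquad\Tr Q\le k+\Xi.
\]
As $p$ is arbitrary, this proves the rest of (i), and (ii) follows by a net argument.
\end{proof}

Part (iii) is in the spirit of the overlap bounds of \cite{CEX}. For Gaussian matrices it has the following short proof.

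\begin{proof}[Proof of Lemma \ref{lem:sing}(iii)]
Fix $z=x+\ii y\in\dd$ with $Ny^2\ge N^\alpha$. Given $X$, let $\bv$ be a circular complex Gaussian vector with covariance $Q$. Put $\varrho=\|\bv\|$ and $\tau=|\bv^\tp\bv|/\varrho^2$. By part (ii), $\varrho\prec1$. The unconditional density of $\bv$ is proportional to
\begin{equation}\label{eq:B1}
\e^{-\varrho^2}\,\ee\big[\det(Y^*Y+\eta^2)\,\e^{-\|Y\bv\|^2/\eta^2}\big].
\end{equation}
It is invariant under phases and real rotations. So we may evaluate it at $\bv=a_+\be_1+\ii a_-\be_2$, where $a_\pm^2=\varrho^2(1\pm\tau)/2$. Assume $N\eta\le\varrho\le N$, and let $b=N\eta^2/\varrho^2\le1/N$. A Gaussian integral over the first two columns of $X$ gives
\[
\ee\,\e^{-\|Y\bv\|^2/\eta^2}=\prod_\pm\Big(\frac b{b+1\pm\tau}\Big)^{N/2}\exp\Big(-\frac N2\,\frac{x^2(1\pm\tau)+y^2(1\mp\tau)}{b+1\pm\tau}\Big).
\]

Let $Y_0$ consist of the last $N-2$ columns of $Y$. By the Schur complement formula,
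\[
\eta^4\le\frac{\det(Y^*Y+\eta^2)}{\det(Y_0^*Y_0+\eta^2)}\le\prod_{j=1,2}\big(\eta^2+\|Y\be_j\|^2\big).
\]
Under the weight $\e^{-\|Y\bv\|^2/\eta^2}$ the law of $Y_0$ is unchanged. The first two columns remain Gaussian and independent of $Y_0$, with polynomially bounded means and variances. So the determinant contributes to \eqref{eq:B1} a factor independent of $\tau$, times a factor between $N^{-C}$ and $N^C$.

On the complex sphere, $(1\pm\tau)/2$ are the normalized eigenvalues of a $2\times2$ real Wishart matrix, so $\tau$ has density proportional to $\tau(1-\tau^2)^{(N-3)/2}$. We conclude that, up to factors between $N^{-C}$ and $N^C$, the density of $\tau$ given $\varrho$ is proportional to
\[
\varphi(\tau)=\frac{\tau(1-\tau^2)^{(N-3)/2}}{\Theta^{N/2}}\exp\Big(\frac{Nb(1+b)|z|^2-2Ny^2\tau^2}\Theta\Big),\qquad\Theta=(1+b)^2-\tau^2\le2.
\]
On $[1/N,2/N]$ we have $\varphi\gtrsim1/N$. For $\tau\ge N^{-\alpha/4}$ we have
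\[
\varphi\le\Theta^{-3/2}\exp(-N^{\alpha/2}/\Theta)\lesssim\exp(-N^{\alpha/2}/4).
\]
Hence, with overwhelming probability, $\tau\le N^{-\alpha/4}$ or $\varrho\le N^{-\eps}$. In both cases $|\bv^\tp\bv|\prec N^{-\alpha/4}$.

By Wick's formula, $2\Tr Q\bar Q=\ee[|\bv^\tp\bv|^2\mid X]\prec N^{-\alpha/2}$. Finally, write $Q+\bar Q=AA^*$ with $A=(Q^{1/2},\bar Q^{1/2})$. The blocks of $A^*A$ show that
\[
\|Q+\bar Q\|\le1+\|Q^{1/2}\bar Q^{1/2}\|\le1+(\Tr Q\bar Q)^{1/2}.
\]
A net argument makes the bound simultaneous in $z$.
\end{proof}

\section{Eigenvalues of Ginibre matrices}\label{app:eig}

We deduce Lemma~\ref{lem:eig} from classical formulas. Correlation functions refer to the eigenvalues of $\sqrt NX$, and $e_n(x)=\sum_{j\le n}x^j/j!$. For $\beta=2$ the eigenvalues are determinantal and the two-point function is at most $\pi^{-2}$. For $\beta=1$ we use the following facts from \cite{EKS,Ed,FN,BS}; see \cite{FM,SW} for odd $N$.

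\begin{enumerate}[label=(\alph*)]
\item The number of real eigenvalues has mean $(1+o(1))\sqrt{2N/\pi}$ and variance $O(\sqrt N)$.

\item By the joint eigenvalue density, the two-point function of the real eigenvalues is
\[
\frac{|x_1-x_2|\,\e^{-(x_1^2+x_2^2)/2}}{2\sqrt{2\pi}\,(N-2)!}\ \ee|\det(A-x_1)\det(A-x_2)|,
\]
where $A$ has size $N-2$ and standard real Gaussian entries. As $\ee\det(A-x)^2=(N-2)!\,e_{N-2}(x^2)$, Cauchy--Schwarz bounds this by $|x_1-x_2|$.

\item The two-point function at $z_1,z_2$ in the upper half-plane is a $4\times4$ Pfaffian indexed by $z_1,\bar z_1,z_2,\bar z_2$. Its $(z,z')$ element has modulus
\[
(2\pi)^{-1/2}|z-z'|\,|e_{N-2}(zz')|\,\varpi(z)\varpi(z'),\qquad\varpi(x+\ii y)^2=\e^{y^2-x^2}\operatorname{erfc}(\sqrt2|y|).
\]
We have $\varpi(z)^2\lesssim\e^{-|z|^2}/(1+|\Im z|)$ and $|e_{N-2}(zz')|\le\e^{|zz'|}$. So the two-point function is $O(1)$ when $|z_1-z_2|\le1$.

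\item An eigenvalue $x+\ii y$ with $y>0$ corresponds to a Schur block $\left(\begin{smallmatrix}x&b\\-c&x\end{smallmatrix}\right)$ with $bc=y^2$. With $\delta=|b-c|$, the intensity of $(x,y,\delta)$ is
\[
\frac2\pi\,\frac{y\delta\,\e^{-\delta^2/2}}{\sqrt{\delta^2+4y^2}}\ \e^{-x^2-y^2}e_{N-2}(x^2+y^2);
\]
see \cite{Ed} and also \cite{BCD}. In particular, the density of non-real eigenvalues is at most $1/\pi$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:eig}]
Part (i) is trivial for $\beta=2$ and follows from (a) for $\beta=1$.

For (ii), suppose first that $\beta=2$ or $|\Im w|>3\ell$. The two-point function is then bounded on the rescaled disc, so $B(w,3\ell)$ contains two eigenvalues with probability $O(N^{-4\alpha})$. This suffices by \eqref{eq:count}. If $\beta=1$, there are $O(N^{1/2+\alpha})$ points with $|\Im w|\le3\ell$. By (d) and (b), the disc around such a point contains a non-real eigenvalue or two real ones with probability $O(N^{-2\alpha})$.

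For (iii) we argue as in \cite{BGZ}. Given an ordered pair $\sigma,\sigma'\in\Sigma$, perform two steps of the Schur decomposition over $\ff$. The leading block is $\left(\begin{smallmatrix}\sigma&t/\sqrt N\\0&\sigma'\end{smallmatrix}\right)$, and
\[
|\langle\br_\sigma,\br_{\sigma'}\rangle|^2=\frac{|t|^2}{|t|^2+N|\sigma-\sigma'|^2}.
\]
The Jacobian does not depend on $t$. So the intensity of $(\sigma,\sigma',|t|)$ is the two-point function times the law of the modulus of a standard Gaussian in $\ff$. Thus with overwhelming probability $|t|\le\log N$ for all pairs, which gives the second claim. An overlap above $1-\gamma$ requires $\sqrt N|\sigma-\sigma'|\le C\sqrt\gamma\,|t|$. By Theorem~\ref{thm:known}(ii) we may assume $|\sigma|\le2$. Integrating the bounds on the two-point functions then gives $O(\gamma m_\beta)$.

For (iv), the eigenvector of the block in (d) satisfies $|\br^\tp\br|=\delta/\sqrt{\delta^2+4y^2}$. The integral of $y/\sqrt{\delta^2+4y^2}$ over those $y>0$ for which this exceeds $t$ equals $\delta(1-t)/(4t)$. It remains to integrate over $\delta>0$ and $|x|\le2\sqrt N$.
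\end{proof}

\end{document}
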